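\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thrm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem*{notation}{Notation}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\str}{\operatorname{str}}
\newcommand{\id}{\operatorname{id}}

\title[Fillings of links of doubly suspended singularities]{Uniqueness of Fillings for Links of Doubly Suspended Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53D35, 57R17; Secondary 32S55, 53D45}

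\begin{document}

\begin{abstract}
We prove that if an isolated hypersurface singularity in $\C^{n+1}$, $n\geq 3$, has Hessian of rank at least two, then every Liouville filling of its link has the Euler characteristic of the Milnor fiber. If $n\geq4$ and the link is a homotopy sphere, then every Stein filling is homotopy equivalent to the Milnor fiber, and diffeomorphic to it for odd $n\neq 15,31,63$. This applies in particular to Ustilovsky's contact spheres.
\end{abstract}
\maketitle

\section{Introduction}

The link of an isolated hypersurface singularity is a contact manifold, and the Milnor fiber is a Stein filling of it. The uniqueness problem for the singularity asks whether there is any other. For the simple surface singularities there is none, by a theorem of Ohta and Ono \cite{OO}. In higher dimensions the first question is whether the link determines the Euler characteristic of its fillings.

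Several uniqueness theorems are known in higher dimensions. Eliashberg, Floer and McDuff \cite{Mc2} treated the standard sphere, which is the link of a smooth point. Their result was extended to subcritically and flexibly fillable manifolds in \cite{BGZ} and \cite{Zh1}, and to unit cotangent bundles of tori in \cite{BGM} and \cite{GKZ}. The link of a node is the unit cotangent bundle of $S^n$. After partial results of Kwon--Zehmisch \cite{KZ} and Kwon--Oba \cite{KO}, Bimmermann, Stratmann and Zehmisch \cite{BSZ} proved that for odd $n$ its symplectically aspherical fillings are unique up to diffeomorphism. See also the recent filling rigidity results of Zhou \cite{Zh2}. On the other hand, Oba \cite{Ob} and Lazarev \cite{La} constructed contact manifolds with many Stein fillings. We know of no earlier result that determines the Euler characteristic of the Stein fillings of a hypersurface link of dimension at least seven and Milnor number at least two.

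We call an isolated singularity $f\colon(\C^{n+1},0)\to(\C,0)$ \emph{doubly suspended} if its Hessian has rank at least two. By the splitting lemma, this means that in suitable coordinates
\[
f=xy-g(z_1,\dots,z_{n-1}).
\]
For $n\geq3$ this class contains all simple singularities, and every isolated singularity enters it once two squares are added. It also contains Brieskorn's two families of links
\[
\Sigma(p,2,\dots,2)\ \ (p\geq 3 \text{ odd},\ n\text{ odd}),\qquad
\Sigma(6k-1,3,2,\dots,2)\ \ (n\geq4\text{ even}),
\]
which are homotopy spheres \cite{Bri}. The first family contains Ustilovsky's exotic contact spheres \cite{Us}, and the second realizes every homotopy $7$-sphere. Our result is the following.

\begin{thrm}
Let $f\colon(\C^{n+1},0)\to(\C,0)$, $n\geq3$, be a doubly suspended singularity with link $Y_f$, Milnor fiber $M_f$ and Milnor number $\mu$.
\begin{enumerate}
\item Every Liouville filling $W$ of $Y_f$ satisfies
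\[
\chi(W)=\chi(M_f)=1+(-1)^n\mu .
\]
\item Suppose that $n\geq4$ and that $Y_f$ is a homotopy sphere. Then every Stein filling $W$ of $Y_f$ is homotopy equivalent to $M_f$. It is diffeomorphic to $M_f$ if $n$ is odd and $n\neq15,31,63$, and also if $n$ is even and $c_{n/2}(W)=0$.
\end{enumerate}
\end{thrm}

Part (1) assumes nothing about the fundamental group, the homology or the Chern classes of $W$. It fails for strong fillings, since one can blow up a point. In part (2) we do not know whether the three excluded values of $n$, or the hypothesis on $c_{n/2}$, can be removed. We make no claim about the symplectic type of $W$, and we claim no novelty for the node.

\begin{cor}\label{cor:mu}
Let $f$ be as in the Main Theorem.
\begin{enumerate}
\item Any isolated hypersurface singularity whose link is contactomorphic to $Y_f$ has the same Milnor number as $f$.
\item If there is a Liouville cobordism from a contact manifold $Y'$ to $Y_f$, then all Liouville fillings of $Y'$ have the same Euler characteristic.
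\end{enumerate}
\end{cor}

\begin{cor}\label{cor:ust}
Let $n\geq5$ be odd, and for odd $p\geq3$ let $\Sigma_p$ be the $(2n-1)$-dimensional contact manifold $\Sigma(p,2,\dots,2)$. If $n\neq15,31,63$, then every Stein filling of $\Sigma_p$ is diffeomorphic to the linear plumbing of $p-1$ copies of $D^*S^n$. For all odd $n\geq5$, there is a Weinstein cobordism from $\Sigma_p$ to $\Sigma_{p'}$ if and only if $p\leq p'$.
\end{cor}

The proof starts from the idea behind Acu's work on the Weinstein conjecture \cite{Ac}. The planar curves at the bottom of an iterated Lefschetz fibration fill the whole manifold, in the sense that their evaluation map has degree one, although some of them break. For the $A_k$-singularities these curves are the annuli $xy=\text{const}$, and the same annuli exist for every doubly suspended singularity. We show that they also fill an arbitrary Liouville filling, and then read off its Euler characteristic from the broken ones. No statement of \cite{Ac} is used.

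In dimension four, capping a filling and counting broken curves goes back to McDuff \cite{Mc1}, and was developed in \cite{OO} and by Wendl \cite{We}. There the curves form a foliation, by positivity of intersections and the adjunction formula. In higher dimensions our curves may cross one another and themselves, and we have no control over the topology of their moduli space. Our substitute for the adjunction formula is Getzler's relation \cite{Ge} among Gromov--Witten invariants of genus zero and one.

\subsection*{Plan of the paper}
Section \ref{sec:back} fixes terminology and states the facts about Gromov--Witten invariants that we need. In Section \ref{sec:conic} we close up a filling to a symplectic manifold filled by conics, and describe how the conics break. Section \ref{sec:proof} contains the genus zero and genus one computations, followed by the proofs of the Main Theorem and its corollaries.

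\section{Background}\label{sec:back}

Cohomology has rational coefficients unless we say otherwise. Contact structures are cooriented, and contactomorphisms preserve coorientations.

\subsection{Links and their fillings}

\begin{definition}
A \emph{Liouville filling} of a closed contact manifold $(Y,\xi)$ is a compact manifold $W$ with $\partial W=Y$ and a $1$-form $\lambda$, such that $d\lambda$ is symplectic, the Liouville vector field points outward along $Y$, and $\ker\lambda|_Y=\xi$.
\end{definition}

A Stein or Weinstein filling of dimension $2n$ is a Liouville filling, and it is built from handles of index at most $n$. We use nothing else about such fillings.

Embed the germ $\{f=0\}$ in some $(\C^N,0)$ and intersect it with a small sphere centered at the origin. The result, with its field of complex tangencies, is the \emph{link} $Y_f$. As a contact manifold it depends only on the analytic germ \cite{Va}, \cite{CNP}. The Milnor fiber $M_f$ is a Stein filling of $Y_f$. It has trivial complex tangent bundle and is homotopy equivalent to a wedge of $\mu$ spheres of dimension $n$ \cite{Mi}.

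\subsection{Gromov--Witten invariants}

Let $(X,\omega)$ be a closed connected symplectic manifold of dimension $2n$ with a compatible almost complex structure $J$. For $\gamma\in H_2(X;\Z)$, the moduli spaces of stable $J$-holomorphic maps in class $\gamma$ carry virtual fundamental classes. These define invariants $\langle a_1,\dots,a_k\rangle_{g,\gamma}\in\Q$ which satisfy the Kontsevich--Manin axioms. See \cite{FO}, or \cite{HS} and \cite{Hi} for a treatment by global Kuranishi charts.

\begin{notation}
Define $[a_1,\dots,a_k]_\gamma\in H^*(X)$ by
\[
\int_X[a_1,\dots,a_k]_\gamma\cup b=\langle a_1,\dots,a_k,b\rangle_{0,\gamma}\qquad\text{for all }b .
\]
For $\gamma\neq0$, let $S_\gamma$ be the class obtained when $k=0$, and put $L_\gamma a=[a]_\gamma$. Thus $S_\gamma$ is the class swept out by the spheres in class $\gamma$. We also write
\[
c(a)=\int_X c_{n-1}(X)\cup a .
\]
The supertrace of a parity-preserving operator on $H^*(X)$ is denoted by $\str$, so that $\str(\id)=\chi(X)$.
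\end{notation}

We use the following standard properties.

\begin{enumerate}
\item[(GW1)] \emph{Support.} The virtual class is a homology class of the moduli space. In particular $\langle a_1,\dots,a_k\rangle_{g,\gamma}=0$ if there is no stable map of genus $g$ in class $\gamma$. If $a_1$ is divisible by the Poincar\'e dual of a closed submanifold $K_1$, then the invariant vanishes when no such map meets $K_1$. If in addition $a_2$ is divisible by the dual of $K_2$, then it vanishes when no such map meets both $K_1$ and $K_2$.

\item[(GW2)] \emph{Regular curves.} Suppose that exactly one stable map of genus zero in class $\gamma$ passes through some given point. Suppose also that it is an embedded sphere, near which $J$ is integrable, with holomorphically trivial normal bundle. Then $c_1(\gamma)=2$, the class $S_\gamma$ has degree zero, and $S_\gamma=1$.

\item[(GW3)] \emph{Divisor axiom.} For $v\in H^2(X)$, $\gamma\neq0$ and $k\geq 0$,
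\[
[v,a_1,\dots,a_k]_\gamma=(v\cdot\gamma)\,[a_1,\dots,a_k]_\gamma .
\]

\item[(GW4)] \emph{Constant maps.} We have $[a,b]_0=a\cup b$, and $[a_1,\dots,a_k]_0=0$ for $k\geq3$. In genus one, $\langle a\rangle_{1,0}=-\frac1{24}c(a)$ and $\langle a,b\rangle_{1,0}=0$.

\item[(GW5)] \emph{Associativity.} For every $\gamma$,
\[
\sum_{\gamma_1+\gamma_2=\gamma}[[a_1,a_2]_{\gamma_1},a_3]_{\gamma_2}
=\sum_{\gamma_1+\gamma_2=\gamma}[a_1,[a_2,a_3]_{\gamma_1}]_{\gamma_2}.
\]
\end{enumerate}

\subsection{Getzler's relation}

Put $[\,\cdots]=\sum_\gamma q^\gamma[\,\cdots]_\gamma$ and $\langle\,\cdots\rangle_1=\sum_\gamma q^\gamma\langle\,\cdots\rangle_{1,\gamma}$, extended linearly over the Novikov variables $q^\gamma$.

\begin{thm}[Getzler \cite{Ge}]\label{thm:getzler}
For every $v\in H^{\mathrm{even}}(X)$,
\begin{align*}
0={}&3\big\langle[v,v],[v,v]\big\rangle_1-4\big\langle v,[v,[v,v]]\big\rangle_1\\
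&-\big\langle[v,v,[v,v]]\big\rangle_1+2\big\langle[v,[v,v,v]]\big\rangle_1\\
&+\tfrac16\str\,[v,[v,v,v],\,\cdot\,]+\tfrac1{24}\str\,[[v,v,v,v],\,\cdot\,]-\tfrac14\str\big([v,v,\,\cdot\,]^2\big).
\end{align*}
\end{thm}

The identity comes from applying the splitting axioms to a linear relation among the codimension two strata of $\overline{\mathcal M}_{1,4}$. It therefore holds for every closed symplectic manifold. The form above is the one used in \cite{DZ}. The last three terms come from dual graphs with a loop, and closing a loop with the diagonal class of $X$ produces a supertrace.

\section{Conic compactifications}\label{sec:conic}

From now on $f=xy-g(z)$ with $z\in\C^{n-1}$ and $n\geq3$, and $W$ is a Liouville filling of $Y_f$.

\subsection{A projective model}

\begin{lemma}\label{lem:base}
There are a smooth projective variety $B$ of complex dimension $n-1$ and a holomorphic map $\phi\colon B\to\CP^1$ with the following property. The fiber $Z_0=\phi^{-1}(0)$ has exactly one singular point $o$, and near $o$ it is defined by $g=0$ in suitable coordinates.
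\end{lemma}

\begin{proof}
By finite determinacy \cite{AGV} we may assume that $g$ is a polynomial. We may also choose $d>\deg g$ so large that adding terms of degree $d$ does not change $g$ up to a change of coordinates.

Consider the linear system on $\CP^{n-1}$ spanned by $z_0^{\,d}\,g(z/z_0)$ and the monomials of degree $d$ in $z_1,\dots,z_{n-1}$. Its only base point is $o=[1:0:\dots:0]$. By Bertini's theorem a general member $\{G=0\}$ is smooth away from $o$, and it has the required germ at $o$.Choose a general hypersurface $\{G'=0\}$ of degree $d$. It misses $o$ and is transverse to $\{G=0\}$. Let $B$ be the blow-up of $\CP^{n-1}$ along $\{G=G'=0\}$, and let $\phi=G/G'$.
\end{proof}

Let $X_0$ be the blow-up of $B\times\CP^1$ along $Z_0\times\{0\}$, and let $\pi\colon X_0\to B$ be the projection. If $w$ is the affine coordinate on $\CP^1$, then over a neighborhood of $(o,0)$ the variety $X_0$ is
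\[
\{(z,w,[a:b]) : aw=b\,g(z)\}.
\]
The chart $a=1$ is smooth, and the chart $b=1$ is the hypersurface $aw=g(z)$. Hence $X_0$ has exactly one singular point, and its germ there is $\{f=0\}$.

The following complex hypersurfaces of $X_0$ avoid the singular point.
\begin{itemize}
\item The section $D_1=B\times\{\infty\}$ of $\pi$. It has trivial normal bundle.
\item The proper transform $D_2$ of $B\times\{0\}$. It is a section of $\pi$, disjoint from $D_1$, with normal bundle $\mathcal O_B(-Z_0)$.
\item The hypersurfaces $P_t=\pi^{-1}(\phi^{-1}(t))\cong\phi^{-1}(t)\times\CP^1$, where $t$ lies in a small closed disk of nonzero regular values of $\phi$. They are pairwise disjoint and have trivial normal bundles.
\item The hypersurface $H=\pi^{-1}(H_B)$, where $H_B\subset B$ is a general very ample divisor.
\end{itemize}
The fibers of $\pi$ over $B\setminus Z_0$ are spheres meeting each of $D_1$ and $D_2$ once. We call them \emph{conics}. A fiber over a point of $Z_0$ is the union of two spheres, one meeting $D_1$ and the other meeting $D_2$.

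\begin{example}
For $g=z_1^2+\dots+z_{n-2}^2+z_{n-1}^{k+1}$ we obtain the $A_k$-singularity. Projecting its Milnor fiber to $z_{n-1}$, then projecting a regular fiber to $z_{n-2}$, and so on, leads to an iterated planar Lefschetz fibration in the sense of \cite{Ac}. The last fibers are the annuli $xy=\text{const}$. Our conics are these annuli with their two punctures filled in by $D_1$ and $D_2$.
\end{example}

\subsection{Closing up a filling}

The divisor $D_1+D_2$ has positive degree on every component of every fiber of $\pi$. Hence $\Theta=D_1+D_2+kH$ is ample for large $k$. Embed $X_0$ in $\CP^N$ so that the hyperplane at infinity cuts out a multiple of $\Theta$ and the singular point is the origin of $\C^N$.

On $\C^N$ the Fubini--Study form is $d\lambda$, where $\lambda$ is a multiple of $d^c\log(1+|\zeta|^2)$. Choose $\epsilon>0$ so small that the ball $\{|\zeta|\leq\epsilon\}$ misses every $P_t$, and so that its boundary cuts out the link. Put
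\[
C=X_0\setminus\{|\zeta|<\epsilon\}.
\]
This is a compact K\"ahler manifold with concave boundary $Y_f$, on which $\lambda$ is a contact form for the link.

Multiply the Liouville form of $W$ by a small constant and attach a piece of the symplectization of $Y_f$, so that the induced contact form becomes $\lambda|_{Y_f}$. Gluing then gives a closed symplectic manifold
\[
X=W\cup_{Y_f}C,
\]
whose symplectic form is exact on $X\setminus(D_1\cup D_2\cup H)$. Fix a compatible almost complex structure $J$ on $X$ that equals the given complex structure on $C$.

We use the letters $D_1$, $D_2$ and $H$ also for the dual classes in $H^2(X)$. We write $P$ for the common dual class of the $P_t$, and $F\in H_2(X;\Z)$ for the class of a conic in some $P_t$. The normal bundles listed above give
\begin{equation}\label{eq:cup}
D_1^2=D_1D_2=P^2=0,\qquad D_2^2=-PD_2 .
\end{equation}
Moreover, $D_1\cdot F=D_2\cdot F=1$ and $H\cdot F=P\cdot F=0$.

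\subsection{Holomorphic curves in the closed manifold}

\begin{definition}
A class $\gamma\in H_2(X;\Z)$ is \emph{effective} if it is nonzero and is represented by a stable $J$-holomorphic map of genus at most one. It is \emph{vertical} if $H\cdot\gamma=P\cdot\gamma=0$. Its \emph{type} is the pair $(D_1\cdot\gamma,\,D_2\cdot\gamma)$.
\end{definition}

\begin{lemma}\label{lem:curves}
Let $u$ be a nonconstant stable $J$-holomorphic map, of any genus, in a class $\gamma$. Then $H\cdot\gamma\geq0$ and $P\cdot\gamma\geq0$. If $\gamma$ is vertical of type $(d_1,d_2)$, then the following hold.
\begin{enumerate}
\item We have $d_1,d_2\geq0$ and $d_1+d_2\geq1$.
\item If $d_i=0$, then $u$ misses $D_i$.
\item If $u$ meets $P_t$, then its image is a conic in $P_t$. In particular $d_1=d_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
All the hypersurfaces involved lie in the interior of $C$, where $J$ is integrable. A nonconstant component of $u$ that is not contained in one of them therefore has nonnegative intersection number with it, and the number is zero only if the two are disjoint. A component contained in $P_t$ has $P$-degree zero. A component contained in $C$ has nonnegative $H$-degree, and this degree is zero only if the component lies in a fiber of $\pi$, since $H_B$ is ample. This proves the first assertion.

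Suppose now that $\gamma$ is vertical. Then every component has $H$-degree and $P$-degree zero. No nonconstant component lies in $D_i$, because it would then lie in a fiber of $\pi$, and $D_i$ is a section. This gives $d_i\geq0$ and (2).

Suppose that some nonconstant component misses $D_1\cup D_2$. By exactness it meets $H$. It is then contained in $H$, and so it covers a component of a fiber of $\pi$. But every such component meets $D_1\cup D_2$. This contradiction completes the proof of (1).

Finally, a nonconstant component that meets $P_t$ is contained in $P_t$, and hence covers a conic. Since $u$ is connected and distinct conics are disjoint, (3) follows.
\end{proof}

Let $\cA$ be the set of vertical classes $A$ of type $(1,0)$ such that both $A$ and
\[
A':=F-A
\]
are effective. This set is finite by Gromov compactness. We assume nothing about the Chern numbers of its elements.

\begin{lemma}\label{lem:fill}
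The conics have the following properties.
\begin{enumerate}
\item They fill $X$ with degree one, that is, $S_F=1$.
\item The only decompositions of $F$ into two or more effective classes are $F=A+A'$ with $A\in\cA$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a point on the conic in $P_t$ that defines $F$. By Lemma \ref{lem:curves}(3), a stable map of genus zero in class $F$ through this point covers that conic, and it does so with degree $D_1\cdot F=1$. The normal bundle of the conic is trivial, so (1) follows from (GW2).

In a decomposition of $F$ into effective classes, each summand has nonnegative $H$-degree and $P$-degree, and is therefore vertical. The types of the summands add up to $(1,1)$, so (2) follows from Lemma \ref{lem:curves}(1).
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

\subsection{Setup}

The main step is a formula for $\chi(X)$ whose right-hand side is computed inside the cap $C$.

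\begin{prop}\label{prop:main}
For every Liouville filling $W$, the manifold $X=W\cup C$ satisfies
\[
\chi(X)=\int_Xc_{n-1}(X)\cup(D_1+D_2+P).
\]
\end{prop}

We prove this by extracting the coefficient of $q^F$ from the associativity relation and from Getzler's relation. Since $S_F=1$, the supertrace of the identity appears, and this is $\chi(X)$. The broken conics contribute three unknown supertraces. All genus one invariants of nonconstant curves drop out, and we are left with four linear equations in four unknowns.

It is convenient to work with the classes
\[
v_1=D_1,\qquad v_2=D_2+\tfrac12P,\qquad \eta=2v_1v_2=Pv_1 .
\]
By \eqref{eq:cup},
\begin{equation}\label{eq:v}
v_1^2=v_2^2=0,\qquad v_1\eta=v_2\eta=0 .
\end{equation}
For $A\in\cA$, the pair $(v_1,v_2)$ takes the values $(1,0)$ on $A$, $(0,1)$ on $A'$, and $(1,1)$ on $F$.

\begin{lemma}\label{lem:vanish}
Let $A\in\cA$. The following hold in genus zero and in genus one.
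\begin{enumerate}
\item An invariant in class $A$ vanishes if one of its insertions is divisible by $v_2$ or by $P$.
\item An invariant in class $A'$ vanishes if one of its insertions is divisible by $v_1$ or by $P$.
\item An invariant in class $F$ vanishes if two of its insertions are divisible by $P$.
\end{enumerate}
In particular, $v_2S_A=v_1S_{A'}=0$ and $L_A\eta=L_{A'}\eta=0$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:curves}, stable maps in class $A$ miss $D_2$ and $P_t$, and those in class $A'$ miss $D_1$ and $P_t$. No stable map in class $F$ meets both $P_t$ and $P_{t'}$ when $t\neq t'$. Now apply (GW1). For the last assertion, note that $\int_X v_2S_A\cup b=\langle v_2b\rangle_{0,A}=0$ for all $b$, and argue in the same way for the other three classes.
\end{proof}

\begin{notation}
With all sums taken over $A\in\cA$, put
\begin{gather*}
T_1=\sum L_{A'}S_A,\qquad T_2=\sum L_AS_{A'},\qquad \tau=\sum\str(L_AL_{A'}),\\
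\kappa_1=\sum\str\,[S_A,\,\cdot\,]_{A'},\qquad \kappa_2=\sum\str\,[S_{A'},\,\cdot\,]_{A}.
\end{gather*}
\end{notation}

\subsection{Genus zero identities}

\begin{lemma}\label{lem:zero}
We have $L_F\eta=T_1+T_2=P$ and
\begin{equation}\label{eq:E1}
\kappa_1+\kappa_2+2\tau=0 .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:fill}(2), only the classes $0$, $A$, $A'$ and $F$ occur when (GW5) is applied with $\gamma=F$. The class $P$ vanishes on all of them, so by (GW3) we have $[P,\,\cdot\,]_\gamma=0$ for $\gamma=A,A',F$. Applying (GW5) to the triples $(P,v_1,a)$ and $(v_1,P,a)$ therefore gives
\begin{equation}\label{eq:eta}
[\eta,a]_F=P\cup L_Fa=L_F(P\cup a).
\end{equation}
Taking $a=v_1$ in the first equality, we get $L_F\eta=P\cup S_F=P$. Since $P^2=0$, equation \eqref{eq:eta} also shows that the operator $[\eta,\,\cdot\,]_F$ has square zero. Its supertrace therefore vanishes.

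Next let $v=v_1-v_2$. Then $v^2=-\eta$, and $v$ takes the values $1$, $-1$ and $0$ on $A$, $A'$ and $F$. Apply (GW5) to $(v,v,a)$ and simplify with (GW3). The result is
\begin{equation}\label{eq:op}
\sum_{A\in\cA}\Big([S_A,a]_{A'}+[S_{A'},a]_A+L_AL_{A'}a+L_{A'}L_Aa\Big)=[\eta,a]_F .
\end{equation}
Taking the supertrace of both sides gives \eqref{eq:E1}.

Finally, put $a=v_1+v_2$ in \eqref{eq:op}. This class takes the values $1$, $1$ and $2$ on $A$, $A'$ and $F$. By (GW3), the left-hand side becomes $2(T_1+T_2)$ and the right-hand side becomes $2L_F\eta$.
\end{proof}

\subsection{Genus one identities}

\begin{lemma}\label{lem:one}
For $r,s\in\Q$ and $v=rv_1+sv_2$,
\begin{equation}\label{eq:master}
\begin{split}
0={}&rs\big((r+s)^2+rs\big)\,c(P)-2\,c\big(r^3s\,T_1+rs^3\,T_2+(r+s)^3v\big)\\
&+(r^4+4r^3s)\,\kappa_1+(s^4+4rs^3)\,\kappa_2+(r+s)^4\chi(X)-12r^2s^2\,\tau .
\end{split}
\end{equation}
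\end{lemma}

\begin{proof}
We compute the coefficient of $q^F$ in each of the seven terms of Theorem \ref{thm:getzler}. By Lemma \ref{lem:fill}(2), only the monomials $1$, $q^A$, $q^{A'}$ and $q^F$ matter. We omit all others, and summation over $A\in\cA$ is understood. From (GW3), (GW4), \eqref{eq:v} and $S_F=1$ we obtain
\begin{align*}
[v,v]&=rs\,\eta+r^2q^AS_A+s^2q^{A'}S_{A'}+(r+s)^2q^F,\\
[\underbrace{v,\dots,v}_{k}]&=r^kq^AS_A+s^kq^{A'}S_{A'}+(r+s)^kq^F\qquad(k=3,4),\\
[v,a]&=va+rq^AL_Aa+sq^{A'}L_{A'}a+(r+s)q^FL_Fa,\\
[v,v,a]&=r^2q^AL_Aa+s^2q^{A'}L_{A'}a+(r+s)^2q^FL_Fa .
\end{align*}
By Lemma \ref{lem:vanish} we also have $vS_A=rv_1S_A$ and $vS_{A'}=sv_2S_{A'}$.

\smallskip
\noindent\emph{First term.} Consider $\langle[v,v],[v,v]\rangle_1$. If the genus one class is $0$, the invariant vanishes by (GW4). If it is $A$ or $A'$, then the remaining class is carried by one insertion, and the other insertion is $rs\,\eta$. If it is $F$, then both insertions are $rs\,\eta$. In these cases the invariant vanishes by Lemma \ref{lem:vanish}. The contribution is $0$.

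\smallskip
\noindent\emph{Second term.} The constant term of $[v,[v,v]]$ is $rs\,v\eta=0$. Since $L_A\eta=L_{A'}\eta=0$, its coefficients of $q^A$ and $q^{A'}$ are $r^3v_1S_A$ and $s^3v_2S_{A'}$. These are inserted into genus one invariants of class $A'$ and $A$ respectively, which vanish by Lemma \ref{lem:vanish}. The coefficient of $q^F$ is inserted into a two-point invariant of class $0$, which vanishes by (GW4). The contribution is $0$.

\smallskip
\noindent\emph{Third term.} Using $L_A\eta=L_{A'}\eta=0$ and Lemma \ref{lem:zero},
\begin{align*}
[v,v,[v,v]]&=q^F\big((r+s)^2rs\,L_F\eta+r^2s^2(T_1+T_2)\big)\\
&=q^F\,rs\big((r+s)^2+rs\big)P .
\end{align*}
By (GW4), the contribution is $\frac1{24}\,rs\big((r+s)^2+rs\big)\,c(P)$.

\smallskip
\noindent\emph{Fourth term.} We have
\[
[v,[v,v,v]]=r^4q^Av_1S_A+s^4q^{A'}v_2S_{A'}+q^F\big(r^3s\,T_1+rs^3\,T_2+(r+s)^3v\big).
\]
The first two summands contribute nothing, for the same reason as in the second term. The contribution is $-\frac1{12}\,c\big(r^3s\,T_1+rs^3\,T_2+(r+s)^3v\big)$.

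\smallskip
\noindent\emph{Fifth term.} The series $[v,v,v]$ has no constant term, and $[v,a,\,\cdot\,]_0=0$. The coefficient of $q^F$ in $[v,[v,v,v],\,\cdot\,]$ is therefore
\[
r^3s\,[S_A,\,\cdot\,]_{A'}+rs^3\,[S_{A'},\,\cdot\,]_A .
\]
The contribution is $\frac16(r^3s\,\kappa_1+rs^3\kappa_2)$.

\smallskip
\noindent\emph{Sixth term.} The coefficient of $q^F$ in $[[v,v,v,v],\,\cdot\,]$ is
\[
r^4[S_A,\,\cdot\,]_{A'}+s^4[S_{A'},\,\cdot\,]_A+(r+s)^4\id .
\]
The contribution is $\frac1{24}\big(r^4\kappa_1+s^4\kappa_2+(r+s)^4\chi(X)\big)$.

\smallskip
\noindent\emph{Seventh term.} The coefficient of $q^F$ in $[v,v,\,\cdot\,]^2$ is $r^2s^2(L_AL_{A'}+L_{A'}L_A)$. The contribution is $-\frac12r^2s^2\tau$.

\smallskip
Adding the seven contributions and multiplying by $24$ gives \eqref{eq:master}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:main}}

Put $(r,s)=(1,0)$ and $(r,s)=(0,1)$ in \eqref{eq:master}. This gives
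\begin{equation}\label{eq:E2}
\chi(X)+\kappa_1=2c(v_1),\qquad\chi(X)+\kappa_2=2c(v_2).
\end{equation}
Next put $(r,s)=(1,-1)$ and use $T_1+T_2=P$. After division by $3$ we get
\begin{equation}\label{eq:E3}
\kappa_1+\kappa_2+4\tau=c(P).
\end{equation}
Equations \eqref{eq:E1} and \eqref{eq:E3} imply that $\kappa_1+\kappa_2=-c(P)$. Adding the two equations \eqref{eq:E2}, we conclude that
\[
\chi(X)=c(v_1)+c(v_2)+\tfrac12c(P)=c(D_1+D_2+P).
\]
\qed

\subsection{Proof of the Main Theorem}

\subsubsection{The Euler characteristic}

The right-hand side of Proposition \ref{prop:main} is the sum of the integrals of $c_{n-1}(TC)$ over the submanifolds $D_1$, $D_2$ and $P_t$ of $C$. It does not depend on $W$. Since $Y_f$ has odd dimension, $\chi(X)=\chi(W)+\chi(C)$. Hence all Liouville fillings of $Y_f$ have the same Euler characteristic. One of them is $M_f$, and part (1) follows.

As a check, the formula can be evaluated directly. Let $Z_t=\phi^{-1}(t)$ be a smooth fiber. The three integrals are $\chi(B)$, $\chi(B)-\chi(Z_t)$ and $2\chi(Z_t)$, so $\chi(X)=2\chi(B)+\chi(Z_t)$. On the other hand, $\chi(C)=\chi(X_0)-1=2\chi(B)+\chi(Z_0)-1$. Thus $\chi(W)=1+\chi(Z_t)-\chi(Z_0)$, and this equals $1+(-1)^n\mu$, because $f$ and $g$ have the same Milnor number.

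\subsubsection{The homotopy type}

Assume now that $n\geq4$, that $Y_f$ is a homotopy sphere, and that $W$ is Stein. Turning a handle decomposition upside down, we see that $W$ is obtained from a collar of $Y_f$ by attaching handles of index at least $n$. So $W$ is $(n-1)$-connected. It also has the homotopy type of an $n$-dimensional complex, and is therefore homotopy equivalent to a wedge of $n$-spheres. By part (1), the number of spheres is $\mu$. This proves that $W\simeq M_f$. The intersection forms of $W$ and $M_f$ are unimodular, since $Y_f$ is a homotopy sphere.

\subsubsection{The diffeomorphism type}

By Bott periodicity, a complex vector bundle of rank $n$ over $S^n$ is trivial if $n$ is odd, and is determined by $c_{n/2}$ if $n$ is even. Under either hypothesis of part (2), the complex bundle $TW$ is therefore trivial.

We use the classification of Wall \cite{Wa}. For $n\geq3$, a compact oriented $(n-1)$-connected $2n$-manifold bounded by a homotopy sphere is determined up to diffeomorphism by two invariants. One is its intersection form. The other is the map $\nu\colon H_n\to\pi_{n-1}(SO(n))$ that records the normal bundles of embedded spheres. For a parallelizable manifold, $\nu$ takes values in the kernel of the stabilization map, which is the cyclic group generated by $TS^n$.

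\smallskip
\noindent\emph{Odd $n$.} A unimodular skew-symmetric form is determined by its rank, so $W$ and $M_f$ have isomorphic intersection forms. If $n=7$, then $\nu=0$ and we are done.

For the other odd $n\geq5$, the map $\nu$ is a quadratic refinement with values in $\Z/2$. The form together with $\nu$ is determined by the rank and the Arf invariant. The boundary is the standard sphere if the Arf invariant is $0$, and the Kervaire sphere if it is $1$ \cite{KM}. By \cite{Bro} and \cite{HHR}, these two spheres are not diffeomorphic unless $n\in\{1,3,7,15,31,63\}$. Since $W$ and $M_f$ have the same boundary, they have the same Arf invariant when $n\neq15,31,63$. Hence they are diffeomorphic. In the three excluded cases, the argument leaves at most two diffeomorphism types.

\smallskip
\noindent\emph{Even $n$.} Here the intersection form is even, and $\nu$ is determined by self-intersection numbers. So it suffices to show that $W$ and $M_f$ have isomorphic intersection forms.

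We first compare signatures. For $0<j<n$, the class $c_j(X)$ vanishes on $W$, and so lifts to $H^{2j}(X,W)=H^{2j}(C,Y_f)$. Since $Y_f$ is a homotopy sphere, this group maps isomorphically onto $H^{2j}(C)$. The lift is therefore determined by $c_j(C)$. Hence every Chern number of $X$ other than $c_n$ can be computed in $(C,Y_f)$, and is the same as that of $M_f\cup C$. By part (1), so is the remaining Chern number $c_n=\chi(X)$. The Hirzebruch signature theorem and Novikov additivity now give $\sigma(W)=\sigma(M_f)$.

The two intersection forms are thus even and unimodular, with the same rank and signature. If they are indefinite, they are isomorphic. If they are definite, then $f$ is a simple singularity, and up to sign its intersection form is the root lattice of the same name \cite[Vol.~II]{AGV}. The only unimodular lattice of type $A$, $D$ or $E$ is $E_8$. Up to sign, $E_8$ is also the only even definite unimodular lattice of rank eight. So the forms are isomorphic in this case too. This completes the proof of the Main Theorem.
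\qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:mu}]
If the link of $f'$ is contactomorphic to $Y_f$, then $M_{f'}$ is a Liouville filling of $Y_f$. Part (1) of the Main Theorem gives $\mu(f')=\mu(f)$.

If $K$ is a Liouville cobordism from $Y'$ to $Y_f$ and $W'$ is a Liouville filling of $Y'$, then $W'\cup K$ is a Liouville filling of $Y_f$. Hence $\chi(W')=\chi(M_f)-\chi(K)$, which does not depend on $W'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ust}]
The manifold $\Sigma_p$ is a homotopy sphere. It is the link of the $A_{p-1}$-singularity, whose Milnor fiber $M_p$ is the linear plumbing of $p-1$ copies of $D^*S^n$. So the first statement is a case of the Main Theorem.

If $p\leq p'$, then $M_{p'}$ is obtained from $M_p$ by attaching Weinstein handles, and this gives the required cobordism. Conversely, let $K$ be a Weinstein cobordism from $\Sigma_p$ to $\Sigma_{p'}$. Then $W=M_p\cup K$ is a Weinstein filling of $\Sigma_{p'}$, so $b_n(W)=p'-1$ by the Main Theorem. Since $K$ has no handles of index greater than $n$, we have $H_{n+1}(W,M_p)=0$. Therefore $H_n(M_p)$ injects into $H_n(W)$, and $p\leq p'$.
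\end{proof}

\end{document}
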